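# Constant mean curvature and the extremal length of a quasi-Fuchsian manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every quasi-Fuchsian manifold of genus $g$ contains embedded incompressible surfaces $\Sigma_t$ of constant mean curvature $\tanh t$ such that $\operatorname{dist}(\Sigma_t,\Sigma_{t'})\ge|t-t'|$. We deduce that the curves joining its two ends have extremal length at least $\pi/(4g-4)$, with equality only for Fuchsian manifolds.

## 1. Introduction

A quasi-Fuchsian manifold is a convex cocompact hyperbolic manifold $M$ homeomorphic to $S\times\mathbb R$, where $S$ is a closed orientable surface of genus $g\ge2$. The simplest examples are the Fuchsian manifolds, whose metric is $dt^2+\cosh^2t\;h$ for a hyperbolic metric $h$ on $S$. The level sets of $t$ then have constant mean curvature $\tanh t$.

Thurston conjectured that a foliation by surfaces of constant mean curvature still exists if $M$ is *almost-Fuchsian*, meaning that it contains a closed minimal surface with principal curvatures in $(-1,1)$ (see [CMS]). Mazzeo and Pacard [MP] foliated a neighborhood of each end of any quasi-Fuchsian manifold. Choudhury, Mazzoli and Seppi [CMS] proved the conjecture near the Fuchsian locus. In the other direction, Huang and Wang [HW] constructed a quasi-Fuchsian manifold with no such foliation.

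Two substitutes are known for general $M$. Guaraco, Lima and Vargas Pallete [GLV] found a foliation in which each leaf is either minimal or has nowhere vanishing mean curvature. Coskunuzer [C1, C2] used minimization to obtain an incompressible surface of each constant mean curvature in $(-1,1)$, and discussed the disjointness of minimizers.

We prove a weak form of Thurston's conjecture that holds for all quasi-Fuchsian manifolds. By a *cross-section* of $M$ we mean a smoothly embedded closed connected surface whose inclusion is a homotopy equivalence.

**Theorem 1.1.** *Every quasi-Fuchsian manifold $M$ admits a $1$-Lipschitz function $s:M\to\mathbb R$, tending to $-\infty$ at one end and to $+\infty$ at the other, and cross-sections $(\Sigma_t)_{t\in\mathbb R}$ such that:*

1. *$\Sigma_t$ has constant mean curvature $\tanh t$;*
2. *$s=t$ on $\Sigma_t$, so that $\operatorname{dist}(\Sigma_t,\Sigma_{t'})\ge|t-t'|$;*
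3. *for every Borel function $F\ge0$ on $M$,*
$$\int_MF\,|\nabla s|\,dV=\int_{\mathbb R}\int_{\Sigma_t}F\,dA\,dt.$$

This does not settle the conjecture, because the surfaces may leave gaps between them. Part (3) says that the gaps carry none of the variation of $s$. That is enough to apply the length-area method as if the foliation existed, and it gives two sharp inequalities.

The first concerns the extremal length $\operatorname{EL}(M)$ of the family of curves that join the two ends of $M$.

**Theorem 1.2.** *Every quasi-Fuchsian manifold $M$ of genus $g$ satisfies*
$$\operatorname{EL}(M)\ge\frac{\pi}{4g-4},$$
*with equality if and only if $M$ is Fuchsian.*

The second is a conformally invariant Hardy inequality in the open unit ball $B\subset\mathbb R^3$. No group appears in its statement, and no regularity is required of the curve.

**Theorem 1.3.** *Let $\Lambda\subset\partial B$ be a Jordan curve with complementary components $\Omega_\pm$. There is a continuous function $u$ on $\overline B\setminus\Lambda$, locally Lipschitz in $B$ and equal to $\pm\pi/2$ on $\Omega_\pm$, such that*
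$$\int_B|\varphi|^3|\nabla u|^3\le27\int_B|\nabla\varphi|^3\tag{1.1}$$
*for every $\varphi\in C^1(\overline B)$ whose support is disjoint from $\Lambda$. If $\Lambda$ is a round circle, then no choice of $u$ allows a smaller constant.*

To our knowledge, these two inequalities and parts (2) and (3) of Theorem 1.1 are new.

Our surfaces are selected by their position rather than by minimizing a functional. For $t>0$, we take $\Sigma_t$ to be the boundary of the largest region whose boundary has mean curvature at most $\tanh t$. This region exists by a theorem of Andersson and Metzger on trapped regions in general relativity [AM]. Being the largest, it contains the appropriate neighborhood of every earlier region, which gives the spacing. It also contains every area-minimizing surface whose boundary lies in its interior, which controls its topology. The principle that outermost surfaces have simple topology appears for minimal surfaces in [HI, Section 4].

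The almost-Fuchsian hypothesis plays no role in this argument, and gaps do occur without it (Remark 5.1). A proof of the full conjecture would have to use that hypothesis to close them.

**Organization.** Section 2 defines extremal length and computes it for Fuchsian manifolds. We construct the largest trapped regions in Section 3 and determine their topology in Section 4. Theorems 1.1 and 1.2 are proved in Section 5, and Theorem 1.3 in Section 6.

## 2. Extremal length

### 2.1. The definition

Label the ends of $M$ as negative and positive. Let $\mathcal C$ be the set of locally rectifiable curves $\mathbb R\to M$ that run from the negative end to the positive end. For a Borel function $\rho:M\to[0,\infty)$, put
$$\ell_\rho=\inf_{\gamma\in\mathcal C}\int_\gamma\rho\qquad\text{and}\qquad\operatorname{vol}_\rho=\int_M\rho^3\,dV.$$
The *extremal length* of $M$ is
$$\operatorname{EL}(M)=\sup_\rho\frac{\ell_\rho^3}{\operatorname{vol}_\rho},$$
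where $\rho$ ranges over the functions with $0<\operatorname{vol}_\rho<\infty$. This is the reciprocal of the modulus of $\mathcal C$ in the sense of [V]. It depends only on the conformal class of the metric.

### 2.2. The Fuchsian case

We will use the function
$$\operatorname{gd}(t)=\int_0^t\operatorname{sech}\tau\,d\tau,$$
which maps $\mathbb R$ onto $(-\pi/2,\pi/2)$.

**Example 2.1.** Suppose that $M$ is Fuchsian. Multiplying $dt^2+\cosh^2t\;h$ by $\operatorname{sech}^2t$ gives the product metric $du^2+h$, where $u=\operatorname{gd}(t)$. In this metric, Hölder's inequality yields $\ell_\rho^3\le\pi^2\int\rho^3\,du$ along each vertical segment. Integrating over $(S,h)$, which has area $4\pi(g-1)$, we get
$$4\pi(g-1)\,\ell_\rho^3\le\pi^2\operatorname{vol}_\rho.$$
Equality holds for $\rho=1$. Hence $\operatorname{EL}(M)=\pi/(4g-4)$.

## 3. Trapped regions

### 3.1. Mean curvature

The mean curvature of a surface with unit normal $\nu$ is $H=\frac12\operatorname{div}\nu=(\kappa_1+\kappa_2)/2$. On the boundary of a domain, we use the outward normal. If $U\subset V$ are smooth domains whose boundaries meet at $x$, then
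$$H_{\partial U}(x)\ge H_{\partial V}(x).\tag{3.1}$$

When a surface in a hyperbolic manifold is pushed along its normal at unit speed, its principal curvatures satisfy $\kappa_i'=1-\kappa_i^2$. Thus $H'\le1-H^2$. As long as the parallel surfaces remain smooth, we obtain
$$H\le\tanh t\ \text{ initially}\quad\Longrightarrow\quad H\le\tanh(t+\delta)\ \text{ at distance }\delta.\tag{3.2}$$

We write $N_\delta(A)$ for the closed $\delta$-neighborhood of a set $A$. Fix a compact convex neighborhood $C$ of the convex core of $M$ with smooth boundary. For $r>0$, the boundary of $N_r(C)$ consists of two cross-sections $P_r^-$ and $P_r^+$, one in each end. Their principal curvatures are at least $\tanh r$.

### 3.2. The largest trapped region

A *lower region* is a closed smooth domain in $M$, possibly disconnected, that contains a neighborhood of the negative end and misses a neighborhood of the positive end. For $t\ge0$, it is *$t$-trapped* if its boundary has mean curvature at most $\tanh t$.

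The following is [AM, Theorem 1.3 and Section 7], applied to the initial data set whose second fundamental form is $-h_0$ times the metric. That theorem requires no energy condition.

**Theorem 3.1** (Andersson–Metzger). *Let $N$ be a compact Riemannian $3$-manifold with boundary $\partial^-N\sqcup\partial^+N$, and let $h_0\in\mathbb R$. Suppose that $H<h_0$ on $\partial^-N$ for the inward normal and $H>h_0$ on $\partial^+N$ for the outward normal. Consider the smooth compact domains in $N$ that contain a neighborhood of $\partial^-N$, miss $\partial^+N$, and satisfy $H\le h_0$ on the rest of their boundary. One of these domains contains all the others, and it satisfies $H=h_0$ on the rest of its boundary.*

**Lemma 3.2.** *For each $t\ge0$, there is a $t$-trapped region $K_t$ containing every $t$-trapped region. Its boundary has constant mean curvature $\tanh t$.*

*Proof.* Let $r>t$. A $t$-trapped region $U$ cannot meet $P_r^+$. Otherwise, there would be a largest $r'\ge r$ for which it meets $P_{r'}^+$, and (3.1) would give $H_{\partial U}\ge\tanh r'$ at a point of contact.

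Now apply Theorem 3.1 to $N_r(C)$ with $h_0=\tanh t$. We obtain a largest element $K^r$ among the $t$-trapped regions whose interior contains $P_r^-$ and everything on its negative side. If $r'>r$, then $K^{r'}\supset K^r$. This makes $K^{r'}$ a competitor for $K^r$, so the two are equal. Finally, every $t$-trapped region is a competitor once $r$ is large enough. ∎

The regions $K_t$ increase with $t$ by definition. In fact, they grow at no less than unit speed.

**Lemma 3.3.** *For all $t,\delta\ge0$, we have $N_\delta(K_t)\subset K_{t+\delta}$.*

*Proof.* Since $\partial K_t$ is compact and embedded, $N_\delta(K_t)$ is a lower region for all small $\delta$. It is $(t+\delta)$-trapped by (3.2). Thus the inclusion holds when $\delta$ is sufficiently small, depending on $t$.

Fix $t$, and let $d$ be the supremum of the numbers up to which the inclusion holds. Suppose that $d<\infty$. For $\delta<d$, we have $N_\delta(K_t)\subset K_{t+d}$. Taking the closure of the union gives $N_d(K_t)\subset K_{t+d}$. The first paragraph, applied at $t+d$, then shows that
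$$N_{d+\varepsilon}(K_t)\subset N_\varepsilon(K_{t+d})\subset K_{t+d+\varepsilon}$$
for all small $\varepsilon>0$. This is a contradiction. ∎

### 3.3. Rounding corners

We will enlarge a trapped region by attaching another domain to it. The resulting corner can be rounded without breaking the bound on the mean curvature. This device is due to Kriele and Hayward [KH, Lemma 6]. We prove the version that we need.

**Lemma 3.4.** *Let $U$ be a $t$-trapped region and let $V\subset M$ be compact. Suppose that in a neighborhood of $M\setminus\operatorname{int}U$, the set $V$ is a smooth domain whose boundary is transverse to $\partial U$ and has mean curvature at most $\tanh t$. Then $U\cup V$ is contained in a $t$-trapped region.*

*Proof.* The boundary of $U\cup V$ is smooth and satisfies $H\le\tanh t$ away from the compact curve $\partial U\cap\partial V$. Near this curve, let $a$ and $b$ be the signed distances to $\partial U$ and $\partial V$, positive on the outside. Their differentials are independent, and the complement of $U\cup V$ is given by $a>0$, $b>0$. We will round the corner of this quadrant in the $(a,b)$-plane.

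Put $m(\theta)=\min(\theta,\pi/2-\theta)$. Choose a smooth nondecreasing function $\Theta$, equal to $0$ on $(-\infty,0]$ and to $\pi/2$ on $[1,\infty)$, such that $\Theta'\ge c_0\,m(\Theta)$ for some $c_0>0$. For example, take $\Theta'>0$ on $(0,1)$, with $\Theta(\tau)=e^{-1/\tau}$ near $0$ and $\Theta(\tau)=\pi/2-e^{-1/(1-\tau)}$ near $1$.

For small $\eta\in(0,1)$, let $\theta(\tau)=\Theta(\tau/\eta)$. Join the two sides of the quadrant by the arc with velocity $(\sin\theta,-\cos\theta)$, where $0\le\tau\le\eta$. Along this arc,
$$0\le a\le\theta\qquad\text{and}\qquad0\le b\le\pi/2-\theta.\tag{3.3}$$
Add to $U\cup V$ the part of the quadrant that the arc cuts off. The result is a lower region.

On the new part of its boundary, the outward normal is a positive multiple of $n=\cos\theta\,\nabla a+\sin\theta\,\nabla b$. The mean curvature there is
$$H=E(x,\theta)-\frac{\theta'\,|\omega|^2}{2|n|},\qquad E(x,\theta)=\frac{\operatorname{tr}_{n^\perp}(\cos\theta\,\nabla^2a+\sin\theta\,\nabla^2b)}{2|n|},$$
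where $\omega$ is the restriction of $\sin\theta\,da-\cos\theta\,db$ to $n^\perp$. By transversality, $|n|$ and $|\omega|$ are bounded away from zero, independently of $\eta$.

The function $E$ is smooth. It is at most $\tanh t$ when $\theta=0$ and $a=0$, and also when $\theta=\pi/2$ and $b=0$. Together with (3.3), this gives $E\le\tanh t+c_1m(\theta)$. Therefore
$$H\le\tanh t+\left(c_1-\frac{c_2}{\eta}\right)m(\theta)$$
for constants $c_1,c_2>0$ independent of $\eta$. It suffices to take $\eta$ small. ∎

## 4. Outermost surfaces are incompressible

Theorem 3.1 says nothing about the genus of $\partial K_t$ or its number of components. We determine both by showing that any tunnel through $K_t$ could be plugged with a thickened minimal surface.

**Lemma 4.1.** *If $t>0$, then the map $H_1(K_t;\mathbb Z)\to H_1(M;\mathbb Z)$ is injective.*

*Proof.* Represent a class in the kernel by a smooth oriented link $\gamma\subset\operatorname{int}K_t$. Choose $r$ so that $\gamma\subset N_r(C)$. Since $N_r(C)$ is a deformation retract of $M$, the link bounds in $N_r(C)$.

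Let $\Delta$ have least mass among the integral currents in $N_r(C)$ with boundary $\gamma$. The nearest point projection onto $N_r(C)$ is $1$-Lipschitz, so $\Delta$ also minimizes mass in $M$. Let $Z$ be its support. By interior regularity in codimension one, $Z\setminus\gamma$ is a smooth minimal surface, properly embedded in $M\setminus\gamma$ (see [F, Chapter 5] for existence and regularity).

Fix a neighborhood $W$ of $M\setminus\operatorname{int}K_t$ at positive distance from $\gamma$. For small $\varepsilon\in(0,t)$, the part of $\partial N_\varepsilon(Z)$ in $W$ is a smooth surface parallel to $Z\setminus\gamma$. By (3.2), its mean curvature is at most $\tanh\varepsilon<\tanh t$. By Sard's theorem, we can choose $\varepsilon$ so that this surface is transverse to $\partial K_t$.

Lemma 3.4 now provides a $t$-trapped region containing $K_t\cup N_\varepsilon(Z)$. As $K_t$ is the largest such region, $N_\varepsilon(Z)\subset K_t$. Hence $\gamma$ bounds in $K_t$. ∎

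By the Gauss equation, a surface in $M$ with mean curvature $\tanh t$ has intrinsic curvature
$$-1+\kappa_1\kappa_2=-\operatorname{sech}^2t-\tfrac14(\kappa_1-\kappa_2)^2.\tag{4.1}$$

**Proposition 4.2.** *If $t>0$, then $\partial K_t$ is a cross-section of $M$.*

*Proof.* Cut off the negative end of $K_t$ along $P_r^-$ for a large $r$. This leaves a compact oriented manifold $K$, homotopy equivalent to $K_t$, with boundary $P_r^-\sqcup\partial K_t$. Let $g_1,\dots,g_k$ be the genera of the components of $\partial K_t$. Lemma 4.1 and Poincaré–Lefschetz duality give
$$2g\ge b_1(K)\ge\tfrac12b_1(\partial K)=g+g_1+\dots+g_k.$$
Each $g_j$ is at least $2$, by (4.1) and the Gauss–Bonnet formula.

The surface $\partial K_t$ is homologous to $P_r^-$, so the projection $M\to S$ has total degree one on it. Some component therefore maps to $S$ with non-zero degree. Such a map is injective on rational cohomology, so that component has genus at least $g$. It follows that $k=1$ and $g_1=g$.

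The map $\partial K_t\to S$ has degree one, hence is surjective on fundamental groups. Surface groups are Hopfian, so this surjection is an isomorphism. Since $\partial K_t$ and $M$ are aspherical, the inclusion is a homotopy equivalence. ∎

## 5. From surfaces to a conformal metric

### 5.1. The function $s$

*Proof of Theorem 1.1.* Exchanging the two ends gives a second family of regions $K'_t$, each containing a neighborhood of the positive end. For $t>0$, put
$$\Sigma_t=\partial K_t\qquad\text{and}\qquad\Sigma_{-t}=\partial K'_t.$$
Let $\Sigma_0$ be a least area surface in the homotopy class of $S$. It is a minimal cross-section [FHS]. If we orient all these surfaces by the normal pointing toward the positive end, then (1) follows from Lemma 3.2 and Proposition 4.2.

Each side of $\Sigma_0$ is $0$-trapped for the appropriate labelling of the ends. Thus
$$K_0\cup K'_0=M\qquad\text{and}\qquad\Sigma_0\subset K_0\cap K'_0.\tag{5.1}$$
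Define
$$s_+(x)=\inf\{t\ge0:x\in K_t\},\qquad s_-(x)=\inf\{t\ge0:x\in K'_t\},\qquad s=s_+-s_-.$$
By Lemma 3.3, the functions $s_\pm$ are finite and $1$-Lipschitz. By (5.1), at least one of them vanishes at each point.

It follows that $s$ is $1$-Lipschitz as well. Indeed, the only case to check is $s(x)>0>s(y)$. A minimizing geodesic from $x$ to $y$ then contains a point $z$ where $s_+$ and $s_-$ both vanish, so that
$$s(x)-s(y)\le\operatorname{dist}(x,z)+\operatorname{dist}(z,y)=\operatorname{dist}(x,y).$$

For $t>0$, the definitions give
$$\{s<t\}\subset K_t\subset\{s\le t\}.\tag{5.2}$$
Since $K_t$ misses a neighborhood of the positive end, $s$ tends to $+\infty$ there. Moreover, Lemma 3.3 shows that $K_{t'}\subset\operatorname{int}K_t$ for $0\le t'<t$, so $s=t$ on $\Sigma_t$. The symmetric statements hold on the negative side, and $s=0$ on $\Sigma_0$ by (5.1). This proves (2).

The level set $\{s=t\}$ has zero volume for all but countably many $t$. For such a $t\ne0$, (5.2) and its counterpart for $K'_{-t}$ show that $\{s>t\}$ agrees with the positive side of $\Sigma_t$ up to a null set. Its perimeter measure is therefore the area measure of $\Sigma_t$. Part (3) is now the coarea formula for functions of bounded variation [AFP, Theorem 3.40], which expresses $|\nabla s|\,dV$ as the integral of these perimeter measures. ∎

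**Remark 5.1.** Suppose that $M$ is foliated by cross-sections $L_t$ of mean curvature $\tanh t$, in their natural order. For $t>0$, the negative side of $L_t$ is $t$-trapped, so it lies in $K_t$. Applying (3.1) at the last leaf that meets $K_t$ gives the reverse inclusion. Our construction thus recovers the foliation whenever it exists.

On the other hand, (5.1) holds for every minimal cross-section, so all of them lie in $\{s=0\}$. If there are several, as in [HW], then the surfaces $\Sigma_t$ do not cover $M$.

### 5.2. The extremal length inequality

*Proof of Theorem 1.2.* Let
$$\operatorname{Lip}s(x)=\limsup_{y\to x}\frac{|s(y)-s(x)|}{\operatorname{dist}(x,y)}.$$
This Borel function is at most $1$ and equals $|\nabla s|$ almost everywhere. Set $\rho=\operatorname{sech}(s)\operatorname{Lip}s$.

Along a curve parametrized by arc length, $\rho$ bounds the derivative of $\operatorname{gd}(s)$ almost everywhere. On a curve in $\mathcal C$, the function $\operatorname{gd}(s)$ runs from $-\pi/2$ to $\pi/2$. Hence $\ell_\rho\ge\pi$.

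Since $\Sigma_t$ has genus $g$, equation (4.1) and the Gauss–Bonnet formula give
$$\operatorname{sech}^2t\,\operatorname{area}(\Sigma_t)=4\pi(g-1)-\frac14\int_{\Sigma_t}(\kappa_1-\kappa_2)^2\,dA.\tag{5.3}$$
Using $|\nabla s|\le1$ and Theorem 1.1(3), we obtain
$$\operatorname{vol}_\rho\le\int_M\operatorname{sech}^3(s)\,|\nabla s|\,dV=\int_{\mathbb R}\operatorname{sech}^3t\,\operatorname{area}(\Sigma_t)\,dt\le4\pi^2(g-1).\tag{5.4}$$
This volume is positive because $s$ is not constant. Therefore
$$\operatorname{EL}(M)\ge\frac{\pi^3}{4\pi^2(g-1)}=\frac{\pi}{4g-4}.$$

If equality holds here, then it holds throughout (5.4). By (5.3), almost every $\Sigma_t$ is then totally umbilic. A complete totally umbilic surface in $\mathbb H^3$ with $|H|<1$ is equidistant from a plane. The ideal boundary of the lift of $\Sigma_t$, which is the limit set of $M$, is thus a round circle, and $M$ is Fuchsian. The converse is Example 2.1. ∎

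## 6. Jordan curves

We now identify $B$ with $\mathbb H^3$. Both sides of (1.1) are conformally invariant, so they can be computed in the hyperbolic metric. We first treat limit sets of quasi-Fuchsian groups and then pass to arbitrary Jordan curves by approximation.

### 6.1. Limit sets

Let $\Lambda$ be the limit set of a quasi-Fuchsian manifold, with $\Omega_+$ corresponding to the positive end. Lift $s$ to $\mathbb H^3$, and denote the preimages of $K_t$ and $\Sigma_t$ by $\widetilde K_t$ and $\widetilde\Sigma_t$.

**Proposition 6.1.** *The function $u=\operatorname{gd}(s)$ satisfies (1.1).*

*Proof.* Put $c=\operatorname{sech}t$. Since $\Sigma_t$ is a cross-section, $\widetilde\Sigma_t$ is complete and simply connected. Its curvature is at most $-c^2$ by (4.1). It is properly embedded and accumulates only on $\Lambda$, so the restriction of $\varphi$ to it has compact support.

We use the standard argument for McKean's inequality [Mc]. By Laplacian comparison, the intrinsic distance $d$ from a point of $\widetilde\Sigma_t$ satisfies $\Delta d\ge c$ in the sense of distributions. Integration by parts gives
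$$c\int_{\widetilde\Sigma_t}|\varphi|^3\le3\int_{\widetilde\Sigma_t}|\varphi|^2|\nabla\varphi|.$$
By Hölder's inequality,
$$\operatorname{sech}^3t\int_{\widetilde\Sigma_t}|\varphi|^3\le27\int_{\widetilde\Sigma_t}|\nabla\varphi|^3.$$

The formula in Theorem 1.1(3) is local, so it also holds in $\mathbb H^3$. Applying it twice and using $|\nabla s|\le1$, we get
$$\begin{aligned}\int_{\mathbb H^3}|\varphi|^3|\nabla u|^3&\le\int_{\mathbb R}\operatorname{sech}^3t\int_{\widetilde\Sigma_t}|\varphi|^3\,dA\,dt\\&\le27\int_{\mathbb R}\int_{\widetilde\Sigma_t}|\nabla\varphi|^3\,dA\,dt\\&=27\int_{\mathbb H^3}|\nabla\varphi|^3|\nabla s|\le27\int_{\mathbb H^3}|\nabla\varphi|^3.\qquad∎\end{aligned}$$

To keep the boundary values of $u$ in a limit, we need an estimate that does not depend on the group.

**Lemma 6.2.** *Let $D\subset\Omega_\pm$ be a closed round disk. If $x$ lies in the half-space bounded at infinity by $D$, at distance $d>0$ from its boundary plane, then $\pm s(x)\ge d$.*

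*Proof.* By symmetry, assume that $D\subset\Omega_+$. If $s(x)<d$, choose $t$ with $\max(0,s(x))<t<d$. Then $x\in\widetilde K_t$ by (5.2).

Let $V$ be the set of points of the half-space at distance at least $d$ from its boundary plane. Use the upper half-space model with $D$ centered at the origin, and consider the dilates $\lambda V$ for $0<\lambda\le1$. The closure of $\widetilde K_t$ at infinity misses $\Omega_+$. Thus $\lambda V$ is disjoint from $\widetilde K_t$ for small $\lambda$, whereas $V$ meets $\widetilde K_t$ at $x$.

The first contact occurs at a point of $\mathbb H^3$, because $\lambda D\subset\Omega_+$. The complement of $\lambda V$ has boundary of mean curvature $\tanh d$. By (3.1), we get $\tanh t\ge\tanh d$, a contradiction. ∎

### 6.2. Approximation

The next lemma uses the classical construction of a quasi-Fuchsian group from a closed chain of circles.

**Lemma 6.3.** *Any two disjoint closed Jordan disks $F_\pm$ in the sphere are separated by the limit set of a quasi-Fuchsian manifold.*

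*Proof.* Place $\infty$ in the interior of $F_+$, and tile the plane by regular hexagons of side $\delta$. If $\delta$ is small, then some simple cycle of edges separates $F_-$ from $F_+$ and has all its vertices at distance more than $2\delta$ from both. Choose a shortest such cycle. No edge of the tiling joins two of its non-consecutive vertices, since that edge would split it into two shorter cycles, one of which still separates.

Draw a circle of radius $\delta/\sqrt2$ around each vertex of the cycle. Consecutive circles meet at right angles. Non-consecutive circles bound disjoint closed disks, because their centers are at least $\sqrt3\,\delta$ apart.

By Poincaré's polyhedron theorem [Ma], the reflections in these circles generate a convex cocompact group. It is isomorphic to the reflection group of a compact right-angled hyperbolic polygon. A torsion-free, orientation-preserving subgroup of finite index is quasi-Fuchsian. Its limit set runs through the chain of disks and separates the two complementary components of their union. These components contain $F_-$ and $F_+$ respectively. ∎

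*Proof of Theorem 1.3.* Exhaust $\Omega_\pm$ by closed Jordan disks $F_\pm^n$. Lemma 6.3 gives a limit set $\Lambda_n$ separating $F_-^n$ from $F_+^n$. Let $s_n$ be the associated function on $\mathbb H^3$, with $F_+^n$ on the positive side.

By Lemma 6.2, there are fixed points $x_\pm$ such that $s_n(x_-)\le0\le s_n(x_+)$ for all large $n$. The functions $s_n$ are $1$-Lipschitz, so a subsequence converges locally uniformly to a $1$-Lipschitz function $s$. The limit satisfies the conclusion of Lemma 6.2 for every closed round disk in $\Omega_\pm$. Hence $u=\operatorname{gd}(s)$ extends continuously to $\Omega_\pm$, with the values $\pm\pi/2$.

If the support of $\varphi$ is disjoint from $\Lambda$, then it is disjoint from $\Lambda_n$ for large $n$. Proposition 6.1 gives (1.1) for $u_n=\operatorname{gd}(s_n)$. The gradients $\nabla u_n$ converge weakly to $\nabla u$ in $L^3$ on compact subsets of $B$. By lower semicontinuity, (1.1) holds for $u$.

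It remains to show that the constant is sharp for a round circle. Send $B$ to a half-space and $\Lambda$ to a line in its boundary. Dividing the Euclidean metric by the squared distance to that line gives the product $\mathbb H^2\times(-\pi/2,\pi/2)$.

Suppose that some $u$ with the required boundary values satisfies (1.1) with constant $A$. By Hölder's inequality, the integral of $|\nabla u|^3$ along each vertical segment is at least $\pi$. Taking $\varphi$ independent of the vertical coordinate, we find that
$$\int_{\mathbb H^2}|\varphi|^3\le A\int_{\mathbb H^2}|\nabla\varphi|^3$$
for every $\varphi\in C_c^1(\mathbb H^2)$.

Let $r$ be the distance from a point of $\mathbb H^2$, and let $\chi$ be a non-zero smooth function supported in $(1,2)$. Take $\varphi=e^{-r/3}\chi(r/R)$. Since the area element is $\sinh r\,dr\,d\theta$, the ratio of the two integrals tends to $27$ as $R\to\infty$. Thus $A\ge27$. ∎

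## References

[AFP] L. Ambrosio, N. Fusco and D. Pallara, *Functions of bounded variation and free discontinuity problems*, Oxford University Press, 2000.

[AM] L. Andersson and J. Metzger, The area of horizons and the trapped region, *Comm. Math. Phys.* 290 (2009), 941–972.

[CMS] D. Choudhury, F. Mazzoli and A. Seppi, Quasi-Fuchsian manifolds close to the Fuchsian locus are foliated by constant mean curvature surfaces, arXiv:2204.05736.

[C1] B. Coskunuzer, Asymptotic $H$-Plateau problem in $\mathbb H^3$, arXiv:1505.00650.

[C2] B. Coskunuzer, Embedded $H$-planes in hyperbolic 3-space, arXiv:1705.02951.

[F] H. Federer, *Geometric measure theory*, Springer, 1969.

[FHS] M. Freedman, J. Hass and P. Scott, Least area incompressible surfaces in 3-manifolds, *Invent. Math.* 71 (1983), 609–642.

[GLV] M. Guaraco, V. Lima and F. Vargas Pallete, Mean curvature flow in homology and foliations of hyperbolic 3-manifolds, preprint, 2021.

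[HI] G. Huisken and T. Ilmanen, The inverse mean curvature flow and the Riemannian Penrose inequality, *J. Differential Geom.* 59 (2001), 353–437.

[HW] Z. Huang and B. Wang, On almost-Fuchsian manifolds, arXiv:0907.2899.

[KH] M. Kriele and S. Hayward, Outer trapped surfaces and their apparent horizon, *J. Math. Phys.* 38 (1997), 1593–1604.

[Ma] B. Maskit, *Kleinian groups*, Springer, 1988.

[Mc] H. P. McKean, An upper bound to the spectrum of $\Delta$ on a manifold of negative curvature, *J. Differential Geom.* 4 (1970), 359–366.

[MP] R. Mazzeo and F. Pacard, Constant curvature foliations on asymptotically hyperbolic spaces, arXiv:0710.2298.

[V] J. Väisälä, *Lectures on $n$-dimensional quasiconformal mappings*, Lecture Notes in Math. 229, Springer, 1971.
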